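# The Error Exponent Below 4/3 is Linear

Claude

*Autonomous unpublished manuscript*

## Abstract

Abboud and Bodwin proved that the distances of an $n$-node graph cannot be stored in $O(n^{4/3-\varepsilon})$ bits without additive error $n^{\delta}$, for some $\delta>0$. They asked how $\delta$ depends on $\varepsilon$. Their construction gives $\delta=\Omega(\varepsilon^2)$, whereas the known upper bounds are linear in $\varepsilon$.

We determine $\delta$ to within a factor of two for all small $\varepsilon$. Any encoding with error $\beta\le n^{1/9}$ needs $n^{4/3-o(1)}/\beta^4$ bits, and any $+\beta$ spanner needs $n^{4/3-o(1)}/\beta^3$ edges. In particular, near-linear space forces error $n^{1/12-o(1)}$. This improves their exponent $1/22$, and also the exponent $1/14$ known for emulators. In the other direction, we construct spanners on $\tilde O(n^{4/3-\varepsilon})$ edges with error exponent $3\varepsilon/5+O(\varepsilon^{3/2})$, improving Chechik's $3\varepsilon/2$.

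The lower bounds use a rounded quadratic weight function that can be realized by small unweighted trees. The spanner construction uses a converse to Behrend's construction for systems of shortest paths.

## 1 Introduction

Throughout, input graphs are undirected and unweighted. A $+\beta$ *spanner* of $G$ is a subgraph in which no distance exceeds its value in $G$ by more than $\beta$. An *emulator* may also use weighted edges outside $G$, provided that it shortens no distance. Most generally, a *compression scheme with error $\beta$* maps each graph to a bitstring from which every distance can be estimated within $\pm\beta$.

With constant error, $O(n^{4/3})$ edges suffice for emulators [DHZ00] and for spanners [BKMP10]. Abboud and Bodwin [AB17] showed that any polynomial saving over this bound costs polynomial error, even for arbitrary compression schemes. They left open the rate of exchange.

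**Open Question 1.** *What is the least $\delta$ such that size $n^{4/3-\varepsilon}$ suffices for error $n^{\delta+o(1)}$?*

Most later work concerns the endpoint $\varepsilon=1/3$. For spanners of linear size, the error exponent lies between $3/17$ [BHVWX24] and $0.403$ [TZ23]. For emulators of linear size, it lies between $1/14$ [BHVWX24] and $0.191$ [Hop24]. Earlier steps include [BV16, HP21, LVWX22, BH22, KP23]. For arbitrary compression schemes, [AB17] proved the lower bound $1/22$.

Near $\varepsilon=0$, the published bounds that we know of differ even in order of magnitude. Chechik [Che13] obtains $\delta=3\varepsilon/2$ for spanners, and Kogan and Parter [KP23] obtain $\delta=3\varepsilon/5$ for emulators. The lower bounds start from lattice points in convex position, as in [Beh46, CE06], and this gives only $\delta=\Omega(\varepsilon^2)$.

### 1.1 Our Results

Our first two theorems give lower bounds along the whole tradeoff curve.

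**Theorem 1.** *For all $n$ and $1\le\beta\le n^{1/9}$, there is an $n$-node graph whose $+\beta$ spanners all have at least $n^{4/3}\beta^{-3}\,2^{-O(\sqrt{\log n})}$ edges.*

**Theorem 2.** *For all $n$ and $1\le\beta\le n^{1/9}$, every compression scheme with error $\beta$ uses at least $n^{4/3}\beta^{-4}\,2^{-O(\sqrt{\log n})}$ bits on some $n$-node graph.*

Thus $n^{1+o(1)}$ bits force error $n^{1/12-o(1)}$. Theorem 2 also applies to emulators, since an emulator edge can be given its true length and stored in $O(\log n)$ bits.

We next show that these exponents are within a factor of two of the truth when $\varepsilon$ is small.

**Theorem 3.** *For every sufficiently small $\varepsilon>0$, every $n$-node graph has a spanner on $\tilde O(n^{4/3-\varepsilon})$ edges with error $\tilde O(n^{3\varepsilon/5+60\varepsilon^{3/2}})$.*

**Theorem 4.** *For every $0<\varepsilon\le 4/21$, every $n$-node graph has an emulator on $\tilde O(n^{4/3-\varepsilon})$ edges with error $\tilde O(n^{\varepsilon/2})$.*

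Theorem 4 is essentially Hoppenworth's construction [Hop24] run at a higher density. The new work in Theorem 3 is a bound on distance preservers that allows emulator edges to be replaced by real paths at low cost. The resulting bounds on $\delta$, for small $\varepsilon$, are as follows.

| | Previous lower | New lower | New upper | Previous upper |
|---|---|---|---|---|
| Spanners | $\Omega(\varepsilon^2)$ | $\varepsilon/3$ | $3\varepsilon/5+O(\varepsilon^{3/2})$ | $3\varepsilon/2$ |
| Emulators and compression | $\Omega(\varepsilon^2)$ | $\varepsilon/4$ | $\varepsilon/2$ | $3\varepsilon/5$ |

These results fall short of a complete answer to Open Question 1: we do not determine the leading constants.

## 2 The Construction

This section proves Theorems 1 and 2. We first explain what causes the quadratic loss in earlier constructions, and how we avoid it.

### 2.1 Technical Overview

We use the obstacle product of [AB17], together with the alternation of coordinates used there and by Hesse [Hes03]. Each critical path follows a lattice line through $L$ small bicliques, called obstacles. It owns one edge in each. Deleting these edges lengthens the path by $2L$, unless it is cheaper to leave the line altogether.

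Earlier constructions prevent such departures by allowing only step vectors in convex position. This discards most vectors, and balancing that loss against the dimension produces $\varepsilon^2$. In a weighted graph, one can instead allow every step $v$ in a box of side $r$ and charge $|v|^2$ for it. Convex weights of this kind appear in [CE06, BH23]. We cannot afford to subdivide each weighted edge, however.

Our plan is to let edges with a common endpoint share their subdivision nodes, so that they form a tree. The danger is that a path can then move sideways between nearby leaves. With quadratic weights, a sideways move by one lattice point can save about $r$ elsewhere.

We remove this saving by rounding. In our weights, each digit of the step vector interacts only with a suitably coarsened position. A sideways move inside an aligned cell of side $\rho$ then saves only about $\rho^2$. A tree can charge this much at every scale, because a square of side $r$ contains only about $r^2/\rho^2$ such cells.

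### 2.2 Starting Point

Fix an even integer $B\ge16$ and an integer $m\ge1$, and let $r=B^m$. An *$i$-cell* is a set of points of $\mathbb Z^2$ with a common value of $(\lfloor x_1/B^i\rfloor,\lfloor x_2/B^i\rfloor)$. A function on a subset of $\mathbb Z^2$ is *smooth* if, for every $i\ge0$, it varies by at most $2B^{2i+2}$ on each $i$-cell.

**Lemma 1.** *There is a set $A\subseteq[0,r/2)^2$ of $r^2/4^m$ integer vectors, containing $0$, and there are functions $F_a:\mathbb Z^2\to\mathbb Z$ for $a\in A$, with the following properties. For $v=y-x\in A$, put*
$$w(x,y)=F_v(y)-F_v(x)-|v|^2 .$$

1. *For every $a\in A\setminus\{v\}$, we have $w(x,y)\ge F_a(y)-F_a(x)-|a|^2+1$.*
2. *We have $0\le w(x,y)\le r^2$.*
3. *Each $F_a$ is smooth and nondecreasing in both coordinates. It varies by at most $4r^2$ on any square of side $r$.*
4. *The functions $w(\cdot,y)$ and $w(x,\cdot)$ are smooth on their domains.*

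*Proof.* We first work in one dimension. Let $V$ consist of the integers $a=\sum_{j<m}a_jB^j$ with $0\le a_j<B/2$. Write $[x]_i=B^i\lfloor x/B^i\rfloor$ for $i\ge0$, and $[x]_i=x$ for $i<0$. Define
$$f_a(x)=2\sum_{j<m}a_jB^j\,[x]_{j-2}.$$

Let $y-x=v\in V$ and put $e_j=[y]_{j-2}-[x]_{j-2}-v$. Then $|e_j|\le B^{j-2}$, and
$$\big(f_v(y)-f_v(x)-v^2\big)-\big(f_a(y)-f_a(x)-a^2\big)=(v-a)^2+2\sum_j(v_j-a_j)B^je_j. \tag{1}$$
Suppose that $k$ is the highest digit in which $v$ and $a$ differ. The restriction on digits gives $|v-a|\ge B^k/2$. The last term of (1) has absolute value at most
$$\sum_{j\le k}B^{2j-1}\le 2B^{2k-1}\le (v-a)^2/2.$$
So (1) is an integer between $\frac12(v-a)^2$ and $\frac32(v-a)^2$.

Now let $A=V^2$, and for $a=(a',a'')$ let $F_a(x)=f_{a'}(x_1)+f_{a''}(x_2)$. Summing (1) over the two coordinates proves property 1. Taking $a=0$ proves property 2.

For property 3, monotonicity is immediate. If $[x]_i=[x']_i$, then the terms of $f_a(x)$ and $f_a(x')$ with $j\ge i+2$ agree. In each other term, the rounded positions differ by less than $B^i$. Hence
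$$|f_a(x)-f_a(x')|\le 2B^i\sum_{j\le i+1}a_jB^j\le B^{2i+2}.$$
If instead $|x-x'|\le r$, then all rounded positions differ by at most $2r$, so $|f_a(x)-f_a(x')|\le 2r^2$. Summing over the coordinates proves property 3.

Finally, property 1 gives $w(x,y)=\max_{a\in A}\big(F_a(y)-F_a(x)-|a|^2\big)$. A maximum of smooth functions is smooth, which proves property 4. ∎

### 2.3 Packing Weights into Trees

Let $\lambda_i=2B^{2i+4}$ and $\Lambda=\sum_{i=0}^m\lambda_i$.

**Lemma 2.** *Let $g\ge1$ be an integer, let $X$ be a nonempty subset of an $r\times r$ square of lattice points, and let $h:X\to\{0,\dots,r^2\}$ be smooth. There is an unweighted rooted tree with leaf set $X$ such that:*

1. *leaf $x$ has depth $g(\Lambda+h(x))$;*
2. *distinct leaves $x,x'$ are at distance at least $g\,|F_a(x)-F_a(x')|+g$, for every $a\in A$;*
3. *the tree has $O(g\,m\,B^4r^2)$ nodes.*

*Proof.* For $0\le i\le m$, take one node for each $i$-cell that meets $X$. Its parent is the enclosing $(i+1)$-cell if $i<m$, and a common root if $i=m$. Let $h(Q)$ be the minimum of $h$ on $Q\cap X$, and let $h(\text{root})=0$. Join each $i$-cell $Q$ to its parent $Q'$ by a path of length
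$$g\big(\lambda_i+h(Q)-h(Q')\big).$$
By our assumptions on $h$, this length lies between $g\lambda_i$ and $2g\lambda_i$.

Property 1 follows by telescoping. For property 2, let $i\le m$ be the largest level at which $x$ and $x'$ lie in different cells. Their distance is at least $2g\lambda_i$, while $|F_a(x)-F_a(x')|\le\lambda_i$ by Lemma 1(3). For property 3, at most $4r^2/B^{2i}$ cells of level $i$ meet $X$. Each level therefore contributes at most $16gB^4r^2$ edges. ∎

### 2.4 Adding the Obstacles

Fix $L\ge2$. Put $g=3L$ and $\mathcal X=\{0,\dots,2Lr-1\}^2$. We build a graph $G$ as follows.

**The obstacles.** There is an obstacle $(t,x,y)$ for each $1\le t\le L$ and $x,y\in\mathcal X$. It is a biclique with an *entry* node for each $b\in A$ on one side, and an *exit* node for each $a\in A$ on the other. Each side also has one spare node, so that the edge deletions below never disconnect an obstacle.

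**The relays.** There is a relay $(t,x',y)$ for each $1\le t<L$ and $x',y\in\mathcal X$. It consists of two trees from Lemma 2 with their roots identified.

- The left tree has leaf set $(x'-A)\cap\mathcal X$ and uses $h=w(\cdot,x')$. Its leaf $x$ is identified with exit $x'-x$ of obstacle $(t,x,y)$.
- The right tree has leaf set $(y+A)\cap\mathcal X$ and uses $h=w(y,\cdot)$. Its leaf $y'$ is identified with entry $y'-y$ of obstacle $(t+1,x',y')$.

Every entry or exit belongs to at most one relay. There are $O(L^5r^4)$ obstacles and relays, so
$$|V(G)|=O(L^6r^6\,mB^4). \tag{2}$$

**The critical paths.** For $x,y\in\{0,\dots,Lr-1\}^2$ and $a,b\in A$, there is a critical path through the obstacles
$$\big(t,\ x+(t-1)a,\ y+(t-1)b\big),\qquad t=1,\dots,L.$$
In each obstacle it uses the edge from entry $b$ to exit $a$, and we say that it *owns* this edge. Between consecutive obstacles it crosses the relay that joins them. An owned edge determines its obstacle and the vectors $a,b$, so no edge has two owners. The number of critical paths is
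$$P=L^4r^8/16^m. \tag{3}$$

**Proof of correctness.** Both theorems rest on the following claim.

**Claim 1.** *Let $\pi$ be a critical path, and let $H\subseteq G$ omit $k$ of the edges that $\pi$ owns. Then the endpoints of $\pi$ are at distance at least $|\pi|+2k$ in $H$.*

*Proof.* Let $a,b$ be the vectors of $\pi$. Give every node of obstacle $(t,x,y)$ the potential
$$\Phi=g\Big(F_a(x)+F_b(y)+t\big(2\Lambda-|a|^2-|b|^2\big)\Big).$$
A simple path between the endpoints of $\pi$ splits into obstacle edges and *passages*. Each passage joins two distinct leaves of one relay. Define its *excess* to be its length minus the change in $\Phi$ along it. There are three kinds of passage.

- A *forward* passage from $(t,x,y)$ to $(t+1,x',y')$ has length $g(2\Lambda+w(x,x')+w(y,y'))$. By Lemma 1(1), its excess is zero if $(x'-x,y'-y)=(a,b)$, and at least $g$ otherwise.
- A *sideways* passage joins two leaves of the same tree. Its excess is at least $g$ by Lemma 2(2).
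- A *backward* passage reverses a forward one. Forward passages do not decrease $\Phi$, because $F_a,F_b$ are nondecreasing and $2\Lambda\ge|a|^2+|b|^2$. So the excess of a backward passage is at least its length, which is at least $g$.

All passages of $\pi$ have zero excess, so the potential difference between its endpoints is $|\pi|-L$. A path with a passage of positive excess therefore has length at least $|\pi|-L+g=|\pi|+2L$.

Any other path visits exactly the obstacles of $\pi$, and crosses each from entry $b$ to exit $a$. Each crossing takes at least one edge. It takes at least three if the owned edge is absent. ∎

### 2.5 Sparsity and Incompressibility

Given $n$ and $\beta\le n^{1/9}$, put $L=\lfloor\beta\rfloor+1$ and $\nu=n/L^6=\Omega(n^{1/3})$. We may assume that $n$ is large. Let $m=\lceil\sqrt{\log\nu}\rceil$. Let $B$ be the largest even integer with $CmB^{6m+4}\le\nu$, where $C$ is the constant in (2).

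Then $B=2^{\Theta(\sqrt{\log n})}$ and $r^6=\nu\,2^{-O(\sqrt{\log n})}$. The graph $G$ has at most $n$ nodes, and we pad it to exactly $n$. By (3),
$$P= L^4\nu^{4/3}\,2^{-O(\sqrt{\log n})}=n^{4/3}\beta^{-4}\,2^{-O(\sqrt{\log n})}.$$

*Proof of Theorem 1.* By Claim 1, a $+\beta$ spanner omits fewer than $L/2$ of the edges owned by each critical path. It thus has at least $PL/2$ edges. ∎

*Proof of Theorem 2.* We use the counting argument of [AB17]. For each set $T$ of critical paths, form $G_T$ by deleting all edges owned by members of $T$. Suppose that $\pi\in T\setminus T'$. Its endpoints are at distance at most $|\pi|$ in $G_{T'}$, and at least $|\pi|+2L$ in $G_T$. No estimate is within $\beta$ of both values. So the $2^P$ graphs $G_T$ need distinct bitstrings. ∎

## 3 Upper Bounds for Spanners and Emulators

A *preserver* for a set of node pairs is a subgraph that keeps their distances exact. An emulator can do this with one edge per pair. The next lemma says that, in a small enough graph, a subgraph can do almost as well.

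**Lemma 3.** *Fix $\lambda>0$ and $\kappa\ge1$, and let $n$ be sufficiently large. Put $L=\lceil n^\lambda\rceil$. Suppose that $d>L^{30\kappa^3}$, and that $N,\beta\le n$ are positive integers with $2\beta N\le dL^\kappa$. Then in any $N$-node graph, any $q$ pairs at distance at most $\beta$ have a preserver on $O((Nd+qL)\log n)$ edges.*

The proof is in the appendix. The general bound $\tilde O(N+(Nq)^{2/3})$ of [BV16, GP26], which improves on [CCTY26] for small $q$, is too weak here. We need $L$ to be an arbitrarily small power of $\beta$.

The rest of the construction combines known ideas. These are the separate treatment of small clusters [BV16], the use of a second spanner or emulator inside clusters [TZ23, Hop24], and path buying [BKMP10].

*Proof of Theorem 3.* Assume that $G$ is connected, and set
$$\lambda=100\varepsilon^{3/2},\quad \kappa=4\varepsilon/\lambda,\quad L=\lceil n^\lambda\rceil,\quad d=n^{1/3-\varepsilon},\quad \beta=\lceil n^{3(\varepsilon+\lambda)/5}\rceil,\quad M=\beta^3d/L.$$
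For small $\varepsilon$, we have $\kappa\ge1$, $\beta^4\le L^\kappa$ and $30\kappa^3\lambda=0.192<1/3-\varepsilon$. So Lemma 3 applies whenever $N\le M$. We also have $L\le d$ and $M\le d^3$.

**Clusters.** By [AP90], there is a family of node sets, called *clusters*, with three properties. Every ball of radius $\beta$ lies in a cluster. Every node lies in $O(\log n)$ clusters. Every cluster induces a subgraph of diameter at most $\Delta=O(\beta\log n)$, where we take $\Delta\ge\beta$.

Call a cluster $C$ *small* if $|C|\le M/\beta$, *large* if $|C|>M$, and *medium* otherwise.

**Segments.** Fix one shortest path for each pair of nodes. Sample *hubs* independently at rate $\Theta(\log n/\beta)$. With high probability, every $\lfloor\beta/2\rfloor$ consecutive nodes of a fixed path include a hub, and every cluster $C$ has $\tilde O(|C|/\beta+1)$ hubs.

Cut each fixed path at hubs into *segments* of length at most $\beta$, all but the last of length at least $\beta/2$. Give each segment a *home*, which is a cluster containing it. A segment with home $C$ has *weight* zero if $C$ is small, and $\min(|C|/M,1)$ otherwise.

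**The initial subgraph.** For each cluster $C$, add the following to $H$:

- a BFS tree of $G[C]$;
- if $C$ is not large, a $+6$ spanner of $G[C]$ on $O(|C|^{4/3})=O(|C|d)$ edges [BKMP10];
- if $C$ is small, a preserver for all pairs of hubs at distance at most $\beta$ in $G[C]$.

By Lemma 3, the last item costs $\tilde O(|C|d+(|C|^2/\beta^2+1)L)=\tilde O(|C|d)$. So $H$ has $\tilde O(nd)$ edges.

Consider a run of consecutive segments of total weight $O(1)$. It has $O(\beta)$ segments with medium homes, each with error at most $6$. It has $O(1)$ segments with large homes, each with error at most $2\Delta$. Its segments with small homes are exact, except possibly the two end segments of the path. Hence the run has error $O(\Delta)$ in $H$.

**Terminals.** Sample a set $T$ of *terminals* independently at rate $\log^3n/M$.

A node lies in the homes of only $O(\log n)$ segments of a given fixed path, since these segments lie in a subpath of length at most $2\Delta$. So the homes of a run of weight $w\ge1$ contain $\Omega(wM/\log n)$ distinct nodes. By Chernoff's bound, with high probability the homes of every such run contain at least $w$ terminals, and $|T|=\tilde O(n/M)$.

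**Path buying.** Let $H^+$ initially equal $H$. While some $s,t\in T$ have error greater than $8\Delta$ in $H^+$, *buy* their fixed path. This means adding to $H^+$, for each segment, a weighted edge of the same length between its endpoints.

Call an ordered pair of terminals *settled* if its error in $H^+$ is at most $3\Delta$. Let $z$ be a terminal in a home of the path being bought. Some segment endpoint is within $\Delta$ of $z$ in $G$, and within $2\Delta$ of $z$ in $H$. So $(s,z)$ and $(t,z)$ are both settled after the purchase. They were not both settled before it, as otherwise
$$\operatorname{dist}_{H^+}(s,t)\le \operatorname{dist}_G(s,z)+\operatorname{dist}_G(z,t)+6\Delta\le\operatorname{dist}_G(s,t)+8\Delta.$$
A bought path of weight $w$ therefore settles at least $\max(1,w)$ new pairs. Both the number of bought paths and their total weight are thus at most $|T|^2$.

We now realize the weighted edges in $H$.

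- At most $\beta|T|^2$ bought segments have medium homes. Applying Lemma 3 in each medium cluster preserves them with $\tilde O(nd+\beta|T|^2L)$ edges in total.
- At most $3|T|^2$ bought segments have large homes or are end segments. We add all of their edges.
- The remaining bought segments are already exact.

Now $\operatorname{dist}_H\le\operatorname{dist}_{H^+}$. Since
$$\beta L|T|^2=\tilde O\!\left(\frac{n^2L^3}{\beta^5d^2}\right)=\tilde O(nd),$$
the graph $H$ has the claimed size.

**The error.** Consider any fixed path. If its weight is less than $4$, its error is $O(\Delta)$. Otherwise, take its shortest prefix and shortest suffix of weight at least $1$. They have no segment in common, and each has weight less than $2$. Their homes contain terminals $s$ and $t$, respectively.

Follow the prefix to the home containing $s$, and use the BFS tree to reach $s$. Then travel to $t$, and rejoin the suffix in the same way. Each part adds $O(\Delta)$ error, so the total error is $\tilde O(\beta)$. ∎

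*Proof of Theorem 4.* Use the same construction with $d=n^{1/3-\varepsilon}$, $\beta=\lceil n^{\varepsilon/2}\rceil$ and $M=\beta^3d$. The assumption $\varepsilon\le4/21$ gives $M=O(d^3)$. In each small cluster, join the hubs directly by $\tilde O(|C|^2/\beta^2+1)=\tilde O(|C|d)$ weighted edges. In place of path buying, join all pairs of terminals directly, using $\tilde O(n^2/M^2)=\tilde O(nd)$ edges. The error analysis is unchanged. ∎

## 4 Conclusion

Just below the $n^{4/3}$ threshold, saving a factor $S$ in space requires error between about $S^{1/4}$ and $S^{1/2}$. For subgraphs, the range is about $S^{1/3}$ to $S^{3/5}$. We close with the questions that remain.

**The leading constants.** Our lower bound spends a factor $L^4$ on giving the critical paths room to spread out. Our upper bounds do not use this spreading. Finding out how much of it is necessary seems to be the main step toward the exact constants. It would also be interesting to know whether arbitrary bitstrings can beat emulators by a polynomial factor.

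**The ends of the curve.** Theorem 3 is useful only for very small $\varepsilon$. At linear size, Theorem 1 is weaker than the spanner bound of [BHVWX24]. Our results also do not settle the size of $+4$ spanners.

## A Dense systems of shortest paths are short

This appendix proves Lemma 3. We first bound an abstract kind of path system, closely related to the bridge-free systems of [BHT23]. We then extract such a system from any large preserver.

**Systems.** A *system* consists of a finite set of nodes with a preorder $\preceq$, and a family of *lines*. Each line is a $\preceq$-nondecreasing sequence of distinct nodes. We require the following.

> **No return.** If distinct lines $\pi,\tau$ share a node $x$, and $y$ comes after $x$ on $\tau$, then $y\not\preceq z$ for every $z\in\pi$.

In particular, two lines share at most one node. The requirement survives deleting nodes or lines, passing to subsequences, and cutting lines into disjoint pieces. It also survives splitting a node into equivalent copies, among which its lines are distributed.

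A system has *type* $(n,L,D)$ if it has $n$ nodes and $p=nD/L$ lines, each with exactly $L$ nodes. Thus $D$ is the average number of lines through a node. The *sparsity* of the system is $X=n/D$. Counting pairs of nodes shows that $X\ge L-1$.

**Lemma 4.** *Fix $\lambda>0$ and $\kappa\ge1$. For sufficiently large $n$, every system of type $(n,L,D)$ with $L\ge n^\lambda$ and $X\le L^\kappa$ has $D\le L^{30\kappa^3}$.*

We prove this by repeatedly lowering the sparsity.

**Lemma 5.** *Fix $\lambda,\eta>0$, and let $n$ be sufficiently large. Suppose that there is a system of type $(n,L,D)$ with $D\ge L\ge n^\lambda$, and let $1\le R\le\sqrt L$. Then there is a system of type $(n',L',D')$ and sparsity $X'$, with $n'\le2n$ and $L'\le L$, such that one of the following holds:*

$$\text{(a)}\quad L'\ge \frac{L}{Rn^\eta},\qquad D'\ge \frac{D}{n^\eta},\qquad X'\le \frac{n^\eta X}{L};$$

$$\text{(b)}\quad L'\ge \frac{L}{n^\eta},\qquad D'\ge \frac{D}{X^2n^\eta},\qquad X'\le \frac{n^\eta X}{R}.$$

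*Proof.* Fix an integer $J>10/\eta$, and let $K=(2n)^{2/J}$. The symbols $\lesssim$ and $\gtrsim$ hide factors $(\log n)^{O_J(1)}$.

Split nodes so that each lies on at most $\lceil D\rceil$ lines. This leaves at most $2n$ nodes. Then repeatedly delete nodes on fewer than $D/8$ lines, and lines with fewer than $L/4$ nodes. At most half of the $nD$ incidences are lost. Now all degrees lie in $[D/8,2D]$, all line sizes lie in $[L/4,L]$, and at least $p/2$ lines remain.

For $x\preceq y$, write $[x,y]=\{z:x\preceq z\preceq y\}$. Call the pair $(x,y)$ *thin* if $|[x,y]|\le\theta$, where $\theta=1000n/L$.

**Step 1: either (a) holds, or there are $O_J(n^2/R)$ thin pairs.**

Let $s=\lfloor L/R\rfloor$. A *move* from $x$ consists of a line through $x$ and an integer $1\le i\le s$. It lands $i$ positions later on that line, or at $\infty$ if the line ends too soon. At least $Ds/8$ moves leave each node, and at most $2Ds$ land on it.

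Fix $y$, and let $E_0=\{\infty\}\cup\{x:x\not\preceq y\}$. Obtain $E_j$ from $E_{j-1}$ by adding every node with more than half of its moves landing in $E_{j-1}$.

The nodes outside $E_0$ form a prefix of each line, so at most $ps^2$ moves enter $E_0$ from outside. Writing $e_j=|E_j\setminus E_0|$, we get
$$(e_j-e_{j-1})\,Ds/16\le ps^2+2Ds\,e_{j-1}.$$
Since $ps/D\le n/R$, it follows that $e_J=O_J(n/R)$. So the bound on thin pairs holds unless some thin pair $(x,y)$ has $x\notin E_J$.

Given such a pair, put $C_j=[x,y]\setminus E_j$. Then $C_0\supseteq\dots\supseteq C_J\ni x$, so $|C_{j-1}|\le K|C_j|$ for some $1\le j\le J$. From each $z\in C_j$, at least half of the moves land in $C_{j-1}$. Hence at least a third of the lines through $z$ have $s/4$ or more nodes in $C_{j-1}$.

Restrict all lines with this property to $C_{j-1}$. They have at least $|C_j|D/24$ incidences there. Cut them into pieces of exactly $\lceil s/4\rceil$ nodes, losing at most half of the incidences. The resulting system on $C_{j-1}$ has $n'\le\theta$, $L'=\Omega(L/R)$ and $D'\ge D/(48K)$. It satisfies (a).

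From now on, assume that there are $O_J(n^2/R)$ thin pairs. We will obtain (b).

**Step 2: many lines lie in many small convex sets.**

Let $\psi(x)=|\{y:x\preceq y\}|$. For each pair $z\preceq z'$ with $\psi(z)-\psi(z')\le\theta$, define the *shell*
$$S(z,z')=\{y: z\preceq y,\ z'\not\preceq y\}.$$
We regard different pairs as different shells, so there are at most $(2n)^2$ shells. Each has at most $\theta$ nodes. If a shell contains $x$ and $y$ with $x\preceq y$, then it contains $[x,y]$, and so $(x,y)$ is thin.

Call an incidence $(x,\tau)$ *gentle* if $x$ has a predecessor and a successor on $\tau$, and $\psi$ drops by at most $\theta/2$ on each of these two steps. The total drop along a line is at most $2n$. So each line has at most $2+L/125\le L/100$ incidences that are not gentle.

Call a node *good* if at least half of its incidences are gentle. The other nodes have at most $pL/50$ incidences in total. The first half of a line has at least $L/9$ nodes. Therefore at least $p/2-9p/50\ge p/4$ lines $\pi$ have a good node $x$ in their first half.

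For such $\pi$ and $x$, let $z$ be the predecessor of $x$ on any line that is gentle at $x$. Let $z'$ be its successor on any such line other than $\pi$. By the no return property, $S(z,z')$ contains the second half of $\pi$. This gives $\Omega(D^2)$ shells containing that half.

**Step 3: choosing a length.**

Let $M=(J+1)^2$, and let $\mu(\sigma)$ be the number of shells containing a run $\sigma$ of consecutive nodes. For each line from Step 2, take a run $\sigma_0$ in its second half. Let its size be the largest multiple of $M^J$ that is at most $L/8$. Given $\sigma_i$, cut it into $M$ equal *blocks*, and let $\sigma_{i+1}$ be a block maximizing $\mu$.

Since $1\le\mu\le K^J$ on these runs, some $i<J$ has $\mu(\sigma_{i+1})\le K\mu(\sigma_i)$. Group the lines by this $i$ and by the dyadic range of $\mu(\sigma_i)$, and keep the largest group. We obtain a family $\Pi$ of $\gtrsim p$ runs, and numbers $\ell\gtrsim L$ and $m\gtrsim D^2$, such that:

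- every $\pi\in\Pi$ consists of $M$ blocks of $\ell$ nodes;
- every $\pi\in\Pi$ lies in between $m$ and $2m$ shells;
- every block lies in at most $2Km$ shells.

Let $\mathcal I=\{(\pi,S):\pi\in\Pi,\ \pi\subseteq S\}$.

**Step 4: making degrees uniform inside shells.**

A *slot* is a triple $(S,j,x)$. Its degree is the number of pairs $(\pi,S)\in\mathcal I$ with $x$ in block $j$ of $\pi$. Let $h=\lfloor\log_2(2n)\rfloor+1$.

For each $(\pi,S)\in\mathcal I$ and each $j$, choose a power of two $d_j$ such that at least $\ell/h$ nodes of block $j$ have slot degree in $[d_j,2d_j)$. Call these nodes, and their slots, *active* for $(\pi,S)$. Keep only the pairs with the most common vector $(d_1,\dots,d_M)$. At least $|\mathcal I|/h^M$ pairs are kept.

Put $\gamma=1/(4Mh^{M+1})$, and apply the following rules for as long as possible.

- If a slot $(S,j,x)$ is active for at least one but fewer than $\gamma d_j$ surviving pairs, deactivate it.
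- If a pair has fewer than $\ell/(2h)$ active nodes in some block, delete it.

At most $|\mathcal I|\ell/d_j$ slots of index $j$ are ever active. So the first rule removes at most $M\gamma|\mathcal I|\ell$ active nodes, summed over all pairs. Each deleted pair has lost at least $\ell/(2h)$ of them, so at least half of the kept pairs survive.

There is an index $a\le M-J-1$ such that
$$d_j\ge d_a/K\qquad\text{for all }a<j\le a+J+1. \tag{4}$$
To find it, start from $a=1$ and jump to a violating $j$ whenever there is one. Each jump divides $d_a$ by more than $K$, so there are at most $J/2$ jumps.

An *anchor* is a triple $(\pi,S,x)$, where $(\pi,S)$ survives and $x$ is active in its block $a$. The number of anchors is
$$\gtrsim|\mathcal I|\ell\gtrsim pmL=nDm. \tag{5}$$
There are at most $(2n)^3$ pairs $(S,x)$, and each occurs in fewer than $2d_a$ anchors. Since $m\gtrsim D^2$, it follows that
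$$d_a\gtrsim D/X^2. \t:tag{6}$$

**Step 5: each anchor yields a system of high degree.**

Fix an anchor $(\pi,S,x)$. In this step we use only runs $\tau$ for which $(\tau,S)$ survives. Start with $P_0=\{\pi\}$, and for $i=1,\dots,J$ define:

- $U_i$, the set of nodes that are active in block $a+1+i$ of some run in $P_{i-1}$;
- $P_i$, the set of runs with an active node of $U_i$ in block $a+1+i$.

Then $P_{i-1}\subseteq P_i$, and Step 4 gives $|P_i|\ell\ge\gamma d_{a+1+i}|U_i|$. Since $|P_J|\le(2n)^2$, some $i$ has $|P_i|\le K|P_{i-1}|$.

For this $i$, put $U=U_i$. From each run in $P_{i-1}$, keep $\lceil\ell/(2h)\rceil$ active nodes of block $a+1+i$. By (4), the resulting system on $U$ has
$$L'\gtrsim L,\qquad D'\gtrsim |P_{i-1}|\ell/|U|\gtrsim d_a/K^2. \tag{7}$$

By induction on $i$, every $y\in U$ lies above all of block $a+1$ of $\pi$. Hence this block lies in $[x,y]$. Also $[x,y]\subseteq S$, so $(x,y)$ is thin.

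**Step 6: some anchor has a small set $U$.**

Let $k(S,x)$ count the runs in $\Pi$ that have $x$ in block $a$ and have block $a+1$ inside $S$. By Step 3,
$$\sum_{S,x}k(S,x)\le 2Km|\Pi|\ell\le2K|\mathcal I|\ell.$$
So for any $K'>0$, at most $4K|\mathcal I|\ell/K'$ anchors have $k(S,x)>K'd_a$. By (5), we may choose $K'\lesssim K$ so that these are at most half of all anchors. Discard them.

Fix a thin pair $(x,y)$, and consider the remaining anchors $(\pi,S,x)$ whose set $U$ contains $y$. If there are any, let $(\pi_0,S_0,x)$ be one. For each of them, block $a+1$ of $\pi$ lies in $[x,y]\subseteq S_0$. There are therefore at most $k(S_0,x)\le K'd_a$ choices of $\pi$, and then at most $2m$ choices of $S$.

Summing over thin pairs, we find that the sets $U$ of the remaining anchors have total size $\lesssim (n^2/R)\,Kd_am$. By (5), one of them has
$$|U|\lesssim Kd_aX/R.$$
By (6) and (7), its system has $L'\gtrsim L$, $D'\gtrsim D/(X^2K^2)$ and $X'\lesssim K^3X/R$. Our choice of $J$ now gives (b). ∎

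*Proof of Lemma 4.* Suppose that $D>L^{30\kappa^3}$. Put $R=L^{1/(10\kappa)}$ and $T=\lfloor14\kappa^2\rfloor+1$. We apply Lemma 5 repeatedly, with this fixed $R$ and with $\lambda/2$ in place of $\lambda$. Choose $\eta$ so small that its loss factors over $T$ applications multiply to at most $R$.

Suppose that we have made $u$ steps of kind (a) and $v$ steps of kind (b), with $u+v\le T$, and that each began with line size at least $\sqrt L$. The sparsity has never exceeded $RX$, and the current parameters satisfy
$$L'\ge \frac{L}{R^{u+1}},\qquad D'\ge\frac{D}{R\,(RX)^{2v}},\qquad 1\le X'\le \frac{RX}{L^{u/2}R^{v}}.$$
The last inequality gives $u\le3\kappa$ and $v\le11\kappa^2$. The first two then give $L'\ge L^{0.6}$ and $D'\ge L$, so Lemma 5 applies again. We can thus make $T$ steps, which contradicts $u+v\le14\kappa^2$. ∎

**From preservers to systems.** As in [CCTY26, GP26], we use the edges of a minimum preserver that one pair cannot do without.

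*Proof of Lemma 3.* Let $Q$ be the set of pairs, and write $\operatorname{opt}(Q')$ for the minimum size of a preserver for $Q'\subseteq Q$. Put $h=2\log_2n$, and suppose that $\operatorname{opt}(Q)>8h(Nd+qL)$.

Choose a nonempty $Q'\subseteq Q$ maximizing $\operatorname{opt}(Q')/|Q'|^{1/h}$. Since $q^{1/h}\le2$, we have $\operatorname{opt}(Q')\ge\operatorname{opt}(Q)/2$. Let $H$ be a minimum preserver for $Q'$, and fix an oriented shortest path in $H$ for each pair. Call an edge *private* if it lies on exactly one of these paths.

Deleting the private edges of one path leaves a preserver for the other pairs. By the choice of $Q'$, each path therefore has at least
$$\operatorname{opt}(Q')\Big(1-\big(1-1/|Q'|\big)^{1/h}\Big)\ge\frac{\operatorname{opt}(Q)}{2h|Q'|}\ge L$$
private edges. A private edge lies on every shortest path in $H$ for its pair, since otherwise it could be deleted from $H$.

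Take the node set $V(H)\times\{0,\dots,2\beta-1\}$, where $V(H)$ includes all $N$ nodes. Put $(u,i)\preceq(v,j)$ when $\operatorname{dist}_H(u,v)\le j-i$. For each fixed path $(v_0,v_1,\dots)$ and each shift $0\le t<\beta$, form the line consisting of the nodes $(v_i,i+t)$ for which $v_iv_{i+1}$ is private.

We check the no return property. Suppose that distinct lines $\pi,\tau$ share a node $x$, and that $y\preceq z$ for some later $y\in\tau$ and some $z\in\pi$. The two lines come from different pairs, because two shifts of one path are disjoint.

In $H$, follow the path of $\pi$ to $x$, and then the path of $\tau$ to $y$. Continue along a shortest path to $z$, and finish along the path of $\pi$. By the definition of $\preceq$, this walk is no longer than the path of $\pi$. So it is a shortest path, and it visits $x$ only once. It leaves $x$ by the private edge of $\tau$, and hence avoids the private edge by which $\pi$ leaves $x$. This is a contradiction.

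Cut the lines into pieces of exactly $L$ nodes, losing at most half of the incidences. The resulting system has $2\beta N\le2n^2$ nodes and at least $\beta\operatorname{opt}(Q)/(4h)$ incidences. So its average degree exceeds $d>L^{30\kappa^3}$, and its sparsity is at most $2\beta N/d\le L^\kappa$. This contradicts Lemma 4, applied with $\lambda/3$ in place of $\lambda$. ∎
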